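\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}
\begin{center}
{\Large\textbf{Exceptional Times for Connectivity in the\\[1mm] Dynamical Uniform Spanning Forest}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The uniform spanning forest of $\Z^d$ is the unoriented counterpart of the discrete web of coalescing random walks. It is a single tree when $d\le4$ and has infinitely many trees when $d\ge5$. For $d\ge 3$, Hutchcroft introduced a stationary dynamics for the forest and asked whether this dichotomy can fail at exceptional times. We answer the question in every dimension: such times exist if and only if $d\le6$. For $d=3$ the tree splits in two on a set of times of Hausdorff dimension $\beta-1$, where $\beta$ is the growth exponent of loop-erased random walk, and there are never more than three trees. For $d=4$ and every $k$, the times with at least $k$ trees have dimension one. For $d=5$ and $d=6$ all of the trees merge into one on a set of times of dimension $1/2$ and $0$, respectively. For $d\ge7$ there are infinitely many trees at all times.
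\end{abstract}

\section{Introduction}
This paper asks whether a stationary system of coalescing random paths can change its connectivity at a random instant. The standard example of such a system is the dynamical discrete web (DyDW) of Howitt and Warren \cite{HW}, in which each site of the oriented square lattice carries an arrow that is refreshed at rate one. We study its counterpart on the unoriented lattice $\Z^d$, $d\ge3$, the dynamical uniform spanning forest.

We start with the static model. Give each vertex of a finite set $\Lambda\subset\Z^d$ an arrow pointing to one of its neighbors, choosing uniformly among the configurations with no directed cycle. As $\Lambda\uparrow\Z^d$ these measures converge to the oriented \emph{uniform spanning forest} \cite{Pem,BLPS}. (On the oriented lattice cycles are impossible, and the same recipe gives the discrete web.) Let $\Gamma_x$ be the path that follows the arrows from $x$, and write $x\con y$ if $\Gamma_x$ and $\Gamma_y$ meet. The equivalence classes of $\con$ are the \emph{trees} of the forest. Pemantle \cite{Pem} proved that almost surely there is one tree if $d\le4$, and there are infinitely many if $d\ge5$.

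Refreshing the arrows independently would create cycles, so they are refreshed along random walk trajectories instead. For $x\in K\subset\Z^d$, let $e_K(x)$ be the probability that simple random walk from $x$ never returns to $K$. For finite $K$ let $\Cp(K)=\sum_{x\in K}e_K(x)$. Sznitman's interlacement measure $\nu$ \cite{Sz} is a measure on doubly infinite transient paths modulo shift, characterized as follows. The trajectories that first enter a finite set $K$ at $x$ have mass $e_K(x)$. From that visit on they are simple random walks, and their past is an independent walk conditioned not to return to $K$. Let trajectories arrive according to a Poisson process of intensity $\nu\otimes d\tau$, $\tau\in\R$. At dynamical time $\tau$, \emph{the arrow at $x$ is the last step out of $x$ taken by the most recent trajectory through $x$}. Hutchcroft \cite{H1} introduced this process, with time and trajectories reversed and time scaled by a constant. He proved that at each fixed $\tau$ the arrows form a uniform spanning forest. We write $\Gamma^\tau_x$ for the paths and $N(\tau)$ for the number of trees at time $\tau$.

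The study of exceptional times goes back to dynamical percolation \cite{HPS}. Critical planar percolation has exceptional times with an infinite cluster \cite{SS}, and on the triangular lattice their dimension is $31/36$ \cite{GPS}. For dynamical random walk, transience fails at exceptional times exactly when $d=3,4$ \cite{BHPS}. Fontes, Newman, Ravishankar and Schertzer \cite{FNRS} and Jenkins \cite{J} found exceptional times in the DyDW at which a single path is subdiffusive or superdiffusive. The connectivity of the DyDW, however, never changes: all paths coalesce at all times \cite[Remark 2.3]{FNRS}. Hutchcroft \cite[Question 7.2]{H1} asked whether the spanning forest is ever disconnected when $d=3,4$, or ever connected when $d\ge5$. His dynamics has since been used to compute static critical exponents \cite{H2,HS}, but as far as we know the question has remained open in every dimension.

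Our results are as follows. Sections \ref{struct} to \ref{low} contain the proofs of the first two.

\begin{thm}\label{split}
If $d=3$, then almost surely $\{\tau:N(\tau)\ge2\}$ is dense in $\R$. If $d=4$, then almost surely $\{\tau:N(\tau)\ge k\}$ is dense in $\R$ for every finite $k$.
\end{thm}

\begin{thm}\label{three}
If $d=3$, then almost surely $N(\tau)\le3$ for all $\tau$, and $N(\tau)=3$ for at most countably many $\tau$.
\end{thm}

Sections \ref{mid} and \ref{high} treat the higher dimensions.

\begin{thm}\label{merge}
If $d=5$ or $d=6$, then almost surely $\{\tau:N(\tau)=1\}$ contains a dense $G_\delta$ subset of $\R$.
\end{thm}

\begin{thm}\label{stable}
If $d\ge7$, then almost surely $N(\tau)=\infty$ for all $\tau$.
\end{thm}

\begin{cor}
For $d\ge3$, Pemantle's theorem fails at exceptional times if and only if $d\le6$.
\end{cor}

In Section \ref{HD} we find the exact size of the exceptional sets. Let $\beta$ be the growth exponent of loop-erased random walk in $\Z^3$. That is, the loop-erasure of a walk run to distance $R$ has expected length of order $R^\beta$. The exponent exists \cite{Sh,LS} and satisfies $1<\beta\le5/3$ \cite{L2}. Numerically, $\beta\approx1.62$.

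\begin{thm}\label{dim}
Almost surely:
\begin{enumerate}[(i)]
\item for $d=3$, $\dim_H\{\tau:N(\tau)\ge2\}=\dim_H\{\tau:N(\tau)=2\}=\beta-1$;
\item for $d=4$, $\dim_H\{\tau:N(\tau)\ge k\}=1$ for every finite $k$;
\item for $d=5,6$, $\dim_H\{\tau:N(\tau)=1\}=\dim_H\{\tau:N(\tau)<\infty\}=(6-d)/2$.
\end{enumerate}
\end{thm}

We do not decide whether $N(\tau)=3$ ever occurs for $d=3$, or whether $N(\tau)=\infty$ ever occurs for $d=4$.

Theorem \ref{split} follows the second moment scheme of \cite{HPS,SS,FNRS,J}. Those papers rely on the independence of disjoint regions, which the forest does not have. We use the ages of the arrows instead: once a path meets a recent trajectory, it never again uses an older one. The passage from pairs of vertices to the whole forest in Theorem \ref{merge} is a Baire category argument, as for limsup random fractals \cite{KPX} and the superdiffusive times of \cite{J}.

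\section{Structure of the Proof of Theorem \ref{split}}\label{struct}
We first fix notation. Let $B_r=\{x\in\Z^d:|x|<r\}$ and let $\mathbf e$ be a unit coordinate vector. The letters $X,Y$ denote simple random walks, with transition probabilities $p_n$ and Green function $G$. Constants $c,C$ may depend on $d$, $k$, fixed exponents and fixed vertices, but not on the scales $r,R,n$ or on dynamical times.

We use the following standard facts freely \cite{L1,LL}: the local limit theorem, Harnack's inequality, and the bounds $p_n\le Cn^{-d/2}$ and $G(x,y)\le C(1+|x-y|)^{2-d}$. Capacity is monotone and subadditive, with $\Cp(K)\le|K|$ and $\Cp(B_r)\le Cr^{d-2}$. Decomposing at the last visit to a finite set $K$ gives
\begin{equation}\label{last}
\Prob_x\big(X[t,\infty)\cap K\ne\emptyset\big)=\sum_{u\in K}\sum_{n\ge t}p_n(x,u)e_K(u)\le C(1+t)^{1-d/2}\Cp(K).
\end{equation}
Every lattice path $\gamma$ of diameter at least $r\ge2$ satisfies
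\begin{equation}\label{pathcap}
\Cp(\gamma)\ge cr/\log r.
\end{equation}
Indeed, $\gamma$ contains a set $K=\{z_1,\dots,z_m\}$ with $m\asymp r$ and $|z_i-z_j|\ge|i-j|$. Summing $1=\sum_jG(z_i,z_j)e_K(z_j)$ over $i$ gives $m\le C\Cp(K)\log r$.

We write $\F_\tau$ for the $\sigma$-field generated by the trajectories that arrive up to time $\tau$. A finite set $K$ is hit at rate $\Cp(K)$, and its arrows do not change between hits. At a fixed time the paths can be generated one after another, in any order, by Wilson's algorithm \cite{W,BLPS}. Each new path begins with the loop-erasure of an independent walk, run until it hits the earlier paths, or forever if it does not.

It is convenient to prove Theorem \ref{split} by approximation from finite volume. Let $\Lambda=B_R$, where $R$ is a large power of two. Replace $\nu$ by the measure $\nu_\Lambda$ that gives mass $(2d)^{-n}$ to each path of $n\ge2$ steps whose endpoints are outside $\Lambda$ and whose other vertices are inside. The same rule as before defines a stationary process of arrows on $\Lambda$. By the Aldous--Broder theorem, at each time they are uniform among the acyclic configurations (see \cite{H1}). Paths now end at their first vertex outside $\Lambda$, and Wilson's algorithm applies with the walks stopped there. Two vertices are in the same tree if their paths meet, endpoints included.

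By reversal, the trajectories first entering $K\subset\Lambda$ at $x$ have $\nu_\Lambda$-mass $e^\Lambda_K(x)$, the probability that a walk from $x$ leaves $\Lambda$ before returning to $K$. So $K$ is hit at rate $\Cp^\Lambda(K):=\sum_{x\in K} e_K^\Lambda(x)\ge\Cp(K)$. The piece of a trajectory between its first and last visits to $K$ equals a given path $(w_0,\dots,w_n)$ in $\Lambda$ with mass $e^\Lambda_K(w_0)(2d)^{-n}e^\Lambda_K(w_n)$. These masses, and their sum, converge as $R\to\infty$ to their values under $\nu$. Hence the arrow process on a fixed finite set, over a bounded time interval, converges in total variation to the one in $\Z^d$.

Fix $k\ge2$. For the forest in $\Lambda$ at a fixed time, define
\begin{align*}
\pi(r)&=\Prob(B_r\text{ meets at least $k$ trees}),\\
Q(x_1,\dots,x_k)&=\Prob(x_1,\dots,x_k\text{ lie in distinct trees}),\qquad Q^*(r)=\max_{x_1,\dots,x_k\in B_r}Q(x_1,\dots,x_k),
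\end{align*}
for $r\le R$. We set $\pi(r)=1$ for $r>R$. Let $h_S(v)$ be the probability that a walk from $v$, stopped on leaving $\Lambda$, avoids $S$. With $\Gamma=\Gamma_{x_1}\cup\dots\cup\Gamma_{x_{k-1}}$, Wilson's algorithm gives
\begin{equation}\label{Qh}
Q(x_1,\dots,x_{k-1},v)=\E\big[h_\Gamma(v);\ x_1,\dots,x_{k-1}\text{ lie in distinct trees}\big].
\end{equation}

Call $(d,k,b)$ \emph{admissible} if either $d=3$, $k=2$ and $b>2-\beta$, or $d=4$, $k\ge2$ and $b>0$. Since $\beta>1$, in both cases we may take $b<1$. The only static estimate we need is the following.

\begin{prop}\label{growth}
If $(d,k,b)$ is admissible, there are $r_0\ge2$ and $C$ such that for all large $R$,
\[
\pi(r)\le Cr^b\pi(r_0)\qquad\text{for all }r\ge r_0.
\]
\end{prop}

Taking $r>R$ shows in particular that $\pi(r_0)>0$. In Section \ref{decsec} we deduce a decorrelation bound, and then Theorem \ref{split}, from Proposition \ref{growth}. The proposition itself is proved in Section \ref{low}.

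\section{A Decorrelation Bound}\label{decsec}
Let $D^\tau$ be the event that $B_{r_0}$ meets at least $k$ trees of the forest in $\Lambda$ at time $\tau$.

\begin{prop}\label{dec}
If $(d,k,b)$ is admissible, there are $r_0$ and $C$ such that for all large $R$ we have $\Prob(D^0)>0$ and
\[
\Prob(D^\tau\cap D^{\tau'})\le C|\tau-\tau'|^{-b}\,\Prob(D^0)^2\qquad\text{whenever }0<|\tau-\tau'|\le1.
\]
\end{prop}

\begin{proof}
Choose $a<b$ with $(d,k,a)$ admissible, and take $r_0$ from Proposition \ref{growth} for the exponent $a$. By stationarity it suffices to show that $\Prob(D^0\mid\F_{-s})\le Cs^{-b}\pi(r_0)$ for $0<s\le1$. For $j\ge0$ put
\[
s_j=2^{-j},\qquad \rho_j=2r_0\,2^{jb/a},
\]
and let $V_j$ be the set of vertices visited by the trajectories arriving in $(-s_j,0]$. When $\rho_j\le R$ we define two events.
\begin{itemize}
\item $H_j$: the set $V_j\cap B_{\rho_j}$ meets at least $k$ trees at time $0$.
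\item $O_j$: for some $x\in B_{r_0}$, the part of $\Gamma_x^{-s_j}$ before its first exit from $B_{\rho_j}$ is hit by no trajectory arriving in $(-s_j,-s_{j+1}]$.
\end{itemize}
When $\rho_j>R$, let $H_j$ be the sure event and let $O_j$ be empty.

At time $0$ the arrow at a vertex of $V_j$ is a step of a trajectory arriving in $(-s_j,0]$, so it points to another vertex of $V_j$. The entire path from such a vertex is therefore determined by these trajectories. Hence $H_j$ is independent of $\F_{-s_j}$. Clearly $\Prob(H_j)\le\pi(\rho_j)$. The event $O_j$ belongs to $\F_{-s_{j+1}}$, and \eqref{pathcap} gives
\[
\Prob(O_j\mid\F_{-s_j})\le\epsilon_j:=|B_{r_0}|\exp(-cs_j\rho_j/\log\rho_j).
\]

Suppose $\rho_j\le R$ and $O_j$ fails. For each $x\in B_{r_0}$, the path $\Gamma_x^{-s_j}$ then meets $V_j$ before leaving $B_{\rho_j}$, and $\Gamma_x^0$ agrees with it up to its first vertex in $V_j$. So every tree that meets $B_{r_0}$ at time $0$ also meets $V_j\cap B_{\rho_j}$. This proves $D^0\setminus O_j\subset H_j$ for all $j$.

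Let $j_0$ be the least $j$ with $s_j\le s$. Considering the first $j\ge j_0$ for which $O_j$ fails, we get
\[
D^0\subset H_{j_0}\cup\bigcup_{j\ge j_0}(O_j\cap H_{j+1}).
\]
The independence noted above and Proposition \ref{growth} now give
\[
\Prob(D^0\mid\F_{-s})\le\pi(\rho_{j_0})+\sum_{j\ge j_0}\epsilon_j\pi(\rho_{j+1})\le C\pi(r_0)\Big(\rho_{j_0}^a+\sum_{j\ge0}\epsilon_j\rho_{j+1}^a\Big).
\]
The last series converges because $b/a>1$, and $\rho_{j_0}^a\le Cs^{-b}$.
\end{proof}

\begin{prop}\label{hit}
Let $(d,k,b)$ be admissible. Let $E\subset\R$ be a compact set of diameter at most one and Lebesgue measure zero, with $\dim_HE>b$. For the forest in $\Z^d$, almost surely $N(\tau)\ge k$ for some $\tau\in E$.
\end{prop}

\begin{proof}
By Frostman's lemma, $E$ carries a probability measure $m$ with $\iint|\tau-\tau'|^{-b}\,dm\,dm<\infty$. In finite volume let $Z=m\{\tau:D^\tau\text{ occurs}\}$. Proposition \ref{dec} gives $\Prob(Z>0)\ge(\E Z)^2/\E Z^2\ge c$, uniformly in large $R$.

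Let $E_L$ be the set of $\tau\in E$ at which there are $k$ vertices of $B_{r_0}$ whose paths, stopped on leaving $B_L$, are pairwise disjoint. This set depends only on the arrows in $B_L$, and it is nonempty if $Z>0$ and $r_0\le L\le R$. Letting $R\to\infty$, we find that in $\Z^d$ we have $\Prob(E_L\ne\emptyset)\ge c$ for all $L\ge r_0$.

Almost surely no trajectory arrives at a time in $E$. Then the arrows in $B_L$ are constant near each point of $E$, so $E_L$ is compact. The sets $E_L$ decrease, so with probability at least $c$ they have a common point $\tau$. At this time a single $k$-tuple in $B_{r_0}$ works for all $L$, and thus $N(\tau)\ge k$.

Finally, the event that $N(\tau)\ge k$ for some $\tau\in E$ is invariant under translations of $\Z^d$. The Poisson process is mixing under these translations, since the $\nu$-mass of trajectories hitting both a finite set $K$ and $K+z$ tends to zero as $|z|\to\infty$. So the event has probability one.
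\end{proof}

Every interval contains Cantor sets of measure zero with dimension arbitrarily close to one. Theorem \ref{split} therefore follows from Proposition \ref{hit}, once Proposition \ref{growth} is proved.

\section{Proof of Theorems \ref{split} and \ref{three}}\label{low}
In this section $d\in\{3,4\}$. We first compare $\pi$ with $Q^*$, and then estimate $Q^*$ in each dimension.

\subsection{From Balls to Points}
The symmetry argument in the next proof is adapted from Lyons, Peres and Schramm \cite{LPS}. We need a bound that is uniform in the absorbing set $S$.

\begin{lem}\label{cube}
Let $\square$ be a cube with $\rho^d$ vertices, $n=\rho^2$ and $t=\lceil n\log^4n\rceil$. Let $S\subset\Z^d$ have finite complement. Start $Y$ at a uniform vertex of $\square$, and let $\eta$ be the loop-erasure of $Y$ stopped on hitting $S$. For all large $\rho$, uniformly in $S$, an independent walk $X$ from any $z\in\square$ satisfies
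\[
\Prob\big(X[0,2t]\cap(S\cup\eta)\ne\emptyset\big)\ge c/\log n.
\]
\end{lem}

\begin{proof}
We have $p_n(z,\cdot)+p_{n+1}(z,\cdot)\ge c\rho^{-d}$ on $\square$. So it is enough to prove the bound for $X[0,t]$ when $X$ also starts at a uniform vertex of $\square$. Then $X$ and $Y$ are independent and identically distributed.

Let $I$ be the number of pairs $(i,j)\in[0,n]^2$ with $X_i=Y_j$. For indices in this range,
\[
\Prob(X_i=Y_j)\ge c\rho^{-d},\qquad \Prob(X_i=Y_j,\ X_{i'}=Y_{j'})\le\rho^{-d}p_{|i-i'|+|j-j'|}(0,0).
\]
The second bound holds because $\Prob(Y_j=u,Y_{j'}=v)\le\rho^{-d}p_{|j-j'|}(u,v)$. Consequently
\[
\E I\ge cn^{2-d/2},\qquad \E I^2\le Cn^{2-d/2}\sum_{l=0}^{2n}(l+1)^{1-d/2}\le Cn^{4-d}\log n.
\]

Call a pair counted by $I$ \emph{useful} if $X[0,i]$ meets $S$, or if $X[0,\infty)$ meets $\eta\cap Y[0,n]$. Let $J$ be the number of useful pairs. Among the pairs counted by $I$, let $I_X$ count those for which $X[0,i]$ meets $S$, let $I_Y$ count those for which $Y[0,j]$ meets $S$, and let $I_0$ count those for which neither happens.

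Condition on $X[0,i]$ and $Y[0,j]$, and suppose $(i,j)$ is counted by $I_0$. Let $\lambda$ be the loop-erasure of $Y[0,j]$. The two continuations, stopped on hitting $S$, are independent and identically distributed walks from the endpoint of $\lambda$. Let $q_X$ and $q_Y$ be the smallest indices of the vertices of $\lambda$ that they visit. Then $\eta$ begins with $\lambda[0,q_Y]$. By symmetry $q_X\le q_Y$ with probability at least $1/2$, and in that case the pair is useful. Since $\E I_X=\E I_Y$, we obtain
\[
\E J\ge\E I_X+\tfrac12\E I_0\ge\tfrac12\E I,\qquad \Prob(J>0)\ge(\E J)^2/\E I^2\ge c/\log n.
\]
If $J>0$, then either $X[0,t]$ meets $S\cup\eta$ or $X[t,\infty)$ meets $Y[0,n]$. By \eqref{last} and the bound $\E\Cp(Y[0,n])\le Cn^{d/2-1}$, the latter event has probability at most $C(n/t)^{d/2-1}\le C/\log^2n$.
\end{proof}

\begin{lem}\label{net}
For every $\epsilon>0$ there is $C$ such that $\pi(r)\le Cr^\epsilon Q^*(3r)$ for $1\le r\le R/3$.
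\end{lem}

\begin{proof}
For bounded $r$ this is a union bound, so let $r$ be large. Fix $\delta\in(0,1/2)$ with $k(d+1)\delta\le\epsilon$, and set $\rho=\lceil r^{1-\delta}\rceil$ and $m=\lceil r^\delta\rceil$. Tile $\Z^d$ by cubes with $\rho^d$ vertices. In each cube that meets $B_{2r}$, choose $m$ independent uniform points, independently of the forest. This gives a set $\Xi\subset B_{3r}$ of at most $Cr^{(d+1)\delta}$ points. The probability that $\Xi$ meets at least $k$ trees is at most $Cr^\epsilon Q^*(3r)$.

Suppose $B_r$ meets at least $k$ trees but $\Xi$ does not. Then for some $x_1,\dots,x_k\in B_r$ the following event $F$ occurs: these vertices lie in distinct trees, and the tree of $x_k$ misses $\Xi$. There are at most $Cr^{dk}$ such tuples, so it suffices to prove
\begin{equation}\label{Fbound}
\Prob(F)\le Cr^d\exp(-r^{\delta/2})\,Q^*(3r).
\end{equation}

Let $\Gamma=\Gamma_{x_1}\cup\dots\cup\Gamma_{x_{k-1}}$, and let $T$ be the union of $\Gamma$ and the paths from $\Xi$. Given these paths, $\Gamma_{x_k}$ avoids $T$ with probability $h_T(x_k)$. Let $X$ be an independent walk from $x_k$ and let $\sigma$ be its exit time from $B_{2r}$. The Markov property at $\sigma$ gives
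\begin{equation}\label{splitF}
\E[h_T(x_k)\mid\Gamma]\le\Prob\big(X[0,\sigma]\cap T=\emptyset\mid\Gamma\big)\sum_{w\in B_{3r}}h_\Gamma(w).
\end{equation}

We bound the first factor in $m$ stages, with $t$ as in Lemma \ref{cube}. Stage $i$ takes place if $\sigma>2(i-1)t$. In it we reveal the $i$th chosen point of the cube containing $X_{2(i-1)t}$, the path from that point, and the next $2t$ steps of $X$. This point has not been examined before. Apply Lemma \ref{cube}, taking $S$ to be the union of $\Lambda^c$, $\Gamma$ and the paths revealed earlier. It shows that $X$ hits $T\cup\Lambda^c$ during the stage with conditional probability at least $c/\log r$. Since $2mt\le Cr^{2-\delta}\log^4r$, the first factor in \eqref{splitF} is at most
\[
\Prob(\sigma\le2mt)+(1-c/\log r)^m\le C\exp(-r^{\delta/2}),
\]
for every value of $\Gamma$. Now \eqref{Fbound} follows from \eqref{Qh}.
\end{proof}

\subsection{Proposition \ref{growth} in Dimension Three}
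Put $\alpha=2-\beta$. For $1\le m<R$, let $\Gamma^{(m)}$ be the part of $\Gamma_0$ from its last visit to the outer boundary of $B_m$ onward. Li and Shiraishi \cite[Corollary 1.3]{LS} proved up-to-constants estimates for the escape probabilities $\mathrm{Es}(R)$ and $\mathrm{Es}(m,R)$. In our notation they read
\begin{equation}\label{Es}
\mathrm{Es}(R)=Q(0,\mathbf e)\asymp R^{-\alpha},\qquad \mathrm{Es}(m,R)=\E\,h_{\Gamma^{(m)}}(0)\asymp(m/R)^\alpha.
\end{equation}
Let $1\le r<R/2$. The function $h_{\Gamma^{(2r)}}$ is nonnegative and harmonic in $B_{2r}$. For $v\in B_r$, Harnack's inequality gives
\[
Q(0,v)\le\E\,h_{\Gamma^{(2r)}}(v)\le C\,\E\,h_{\Gamma^{(2r)}}(0)\le C(r/R)^\alpha.
\]
Since $Q(u,v)\le Q(0,u)+Q(0,v)$, we get $Q^*(r)\le C(r/R)^\alpha$. This is trivially true for $R/2\le r\le R$ as well. Lemma \ref{net} now gives $\pi(r)\le Cr^{\alpha+\epsilon}R^{-\alpha}$ for $r\le R/3$, and again the bound is trivial for larger $r$. As $\pi(2)\ge Q(0,\mathbf e)\ge cR^{-\alpha}$, the proposition holds with $r_0=2$.\qed

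\subsection{Proposition \ref{growth} in Dimension Four}
Here we do not need the asymptotics of $Q$. We show instead that $Q$ is almost harmonic in each variable. The input is the fact that in $\Z^4$
\[
\kappa(r):=r^{-1}\,\E\Cp(X[0,r])\longrightarrow0\qquad\text{as }r\to\infty,
\]
see \cite{JO}. For $r\le R/2$ a power of two, let $\mu_r$ be the exit distribution from $B_r$ of a walk started at $0$, and put
\[
f(r)=\int Q\,d\mu_r^{\otimes k}.
\]
If $h\ge0$ is subharmonic in $\Lambda$, then $\int h\,d\mu_r$ increases with $r$. Harnack's inequality for the harmonic extension of $h$ into $B_r$ also gives
\begin{equation}\label{meanval}
\max_{B_{r/2}}h\le C\int h\,d\mu_r.
\end{equation}
Every $h_S$ is subharmonic in $\Lambda$, so by \eqref{Qh} $Q$ is subharmonic in each variable. Thus $f$ is increasing and $Q^*(r/2)\le Cf(r)$. We claim that
\begin{equation}\label{incr}
f(2r)-f(r)\le C\kappa(r)f(32r)\qquad\text{for }r\le R/64.
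\end{equation}

The function $u\mapsto\int G(z,u)\,\mu_r(dz)$ equals $G(0,u)$ outside $B_r$ and is harmonic inside, so it is at most $Cr^{-2}$ everywhere. By \eqref{last},
\begin{equation}\label{muhit}
\Prob_{\mu_r}(X\text{ hits }K)\le Cr^{-2}\Cp(K).
\end{equation}
Run a walk from $\mu_r$ until its exit time $\sigma$ from $B_{2r}$. Then $X_\sigma$ has law $\mu_{2r}$, and for any set $\Gamma$,
\[
\int h_\Gamma\,d\mu_{2r}-\int h_\Gamma\,d\mu_r=\E\big[h_\Gamma(X_\sigma);\,X[0,\sigma)\cap\Gamma\ne\emptyset\big]\le Cr^{-2}\Cp(\Gamma\cap B_{2r})\int h_\Gamma\,d\mu_{8r}.
\]
Change the $k$ factors in $f$ from $\mu_r$ to $\mu_{2r}$ one at a time. By \eqref{Qh}, Wilson's algorithm and the subadditivity of capacity,
\begin{equation}\label{incr2}
f(2r)-f(r)\le Cr^{-2}\max_{x_1,\dots,x_k\in B_{16r}}\E\big[\Cp(\Gamma_{x_1}\cap B_{2r});\ x_1,\dots,x_k\text{ lie in distinct trees}\big].
\end{equation}

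To bound this expectation, first generate $\Gamma'=\Gamma_{x_2}\cup\dots\cup\Gamma_{x_k}$, and then generate $\Gamma_{x_1}$ from a walk $X$. The set $\Gamma_{x_1}\cap B_{2r}$ is covered by those blocks $X[jr,(j+1)r]$ that start in $B_{3r}$ before $X$ leaves $\Lambda$. Such a block stays in $B_{4r}$. For the trees to be distinct, the walk must avoid $\Gamma'$ from the end of the block until it leaves $\Lambda$. Moreover
\[
\sum_{j\ge0}\Prob(X_{jr}\in B_{3r})\le1+\sum_{j\ge1}\min(1,Cr^2/j^2)\le Cr.
\]
By subadditivity and the Markov property at both ends of each block, the conditional expectation given the other paths is at most
\[
Cr\cdot r\kappa(r)\cdot\max_{B_{4r}}h_{\Gamma'}\le Cr^2\kappa(r)\int h_{\Gamma'}\,d\mu_{8r}.
\]
It is zero unless $x_2,\dots,x_k$ lie in distinct trees. By \eqref{Qh}, the right side of \eqref{incr2} is therefore at most $C\kappa(r)Q^*(16r)$. This proves \eqref{incr}.

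We use \eqref{incr} in an induction that runs from large scales to small ones. Covering by blocks of length $R$ as above gives $\E\Cp(\Gamma_x)\le CR^2\kappa(R)$ for all $x\in\Lambda$. By \eqref{muhit} and a union bound over pairs, $f(R/64)\ge1-C\kappa(R)$. Fix $\epsilon\in(0,1)$. For large $R$ it follows that
\begin{equation}\label{double}
f(2r)\le2^\epsilon f(r)
\end{equation}
for $R/64\le r\le R/4$. Now let $r<R/64$, and suppose that \eqref{double} holds at $2r$, $4r$, $8r$ and $16r$. Then $f(32r)\le16f(2r)$, so \eqref{incr} gives $(1-16C\kappa(r))f(2r)\le f(r)$. This implies \eqref{double} at $r$, provided $r\ge r_1$ for a power of two $r_1$ that does not depend on $R$.

Set $r_0=2r_1$. We have shown that $f(r)\le r^\epsilon f(r_1)\le r^\epsilon\pi(r_0)$ for all powers of two $r\in[r_1,R/2]$. For arbitrary $r\in[r_0,R/24]$, choose a power of two $r'\in[6r,12r]$. Lemma \ref{net} gives
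\[
\pi(r)\le Cr^\epsilon Q^*(3r)\le Cr^\epsilon f(r')\le Cr^{2\epsilon}\pi(r_0).
\]
For $r>R/24$ we have $\pi(r)\le1\le2f(R/2)\le Cr^\epsilon\pi(r_0)$. This completes the proof of Proposition \ref{growth}, and of Theorem \ref{split}.\qed

\subsection{At Most Three Trees in Dimension Three}
Let $d=3$. For the forest in $\Z^3$, let $A_r(x_1,\dots,x_k)$ be the event that no two of the $x_i$ are joined by a path of forest edges, each having an endpoint in $B_r$. Orientations are ignored here. On the edges touching $\Lambda=B_R$, the forest in $\Z^3$ stochastically dominates the forest in $\Lambda$ \cite[Chapter 10]{LP}. Hence
\begin{equation}\label{dom}
\Prob(A_R(x_1,\dots,x_k))\le Q(x_1,\dots,x_k).
\end{equation}
The next proof averages over translations, in the spirit of Lawler's non-intersection estimates \cite[Chapter 3]{L1}.

\begin{lem}\label{arms}
Fix $x,y,z,w\in\Z^3$ with $x$ and $y$ adjacent. Then $\Prob(A_r(x,y,z))=O(1/r)$ and $\Prob(A_r(x,y,z,w))=o(1/r)$.
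\end{lem}

\begin{proof}
For $u\in B_{R/4}$ we have $\Lambda-u\subset B_{2R}$. By translation invariance and \eqref{dom},
\[
\Prob(A_{2R}(x,y,z))\le Q_u:=Q(x+u,y+u,z+u),
\]
and likewise for four points. So for the first claim it is enough to show that $\sum_{u\in B_{R/4}}Q_u\le CR^2$.

Suppose $x+u$ and $y+u$ lie in different trees of the forest in $\Lambda$. The reversal of $\Gamma_{x+u}$ followed by $\Gamma_{y+u}$ is then a self-avoiding path $\eta=(\eta_0,\dots,\eta_n)$ with only its endpoints outside $\Lambda$. The probability of obtaining a given such path through the edge $(x+u,y+u)$ equals $\Prob(\Gamma_{\eta_1}=(\eta_1,\dots,\eta_n))$. This is because both events prescribe the arrows on $\eta\cap\Lambda$ and allow the same configurations of the other arrows.

Given $\eta$, the vertex $z+u$ lies in a third tree with probability $h_\eta(z+u)$. Let $v$ be a vertex of $\eta$ nearest to $z+u$ in graph distance. This distance is bounded, so $v\in B_{R/2}$ for large $R$, and each $v$ arises from boundedly many $u$. Forcing a walk from $v$ along a shortest path to $z+u$ shows that $h_\eta(z+u)\le Ce^\Lambda_{\eta\cap B_{R/2}}(v)$. Summing first over $u$ and then over $\eta$, we obtain
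\[
\sum_{u\in B_{R/4}}Q_u\le C\sum_{a}\E\Cp^\Lambda(\Gamma_a\cap B_{R/2})\le C\Cp^\Lambda(B_{R/2})\sum_a\Prob_a(X\text{ hits $B_{R/2}$ before leaving }\Lambda),
\]
where $a$ runs over the vertices of $\Lambda$ adjacent to $\Lambda^c$. By the definition of $\nu_\Lambda$, the last sum is at most $6\Cp^\Lambda(B_{R/2})$. The Dirichlet principle gives $\Cp^\Lambda(B_{R/2})\le CR$, and the first claim follows.

Adding the fourth point multiplies $Q_u$ by at most $\omega(R)$. Here $\omega(R)$ is the largest probability, over self-avoiding paths $\gamma$ from $x$ to $B_{R/2}^c$, that a walk from $w$ avoids $\gamma$ before leaving $B_{R/2}$. If $\omega(R)$ did not tend to zero, a subsequential limit of these paths would be an infinite self-avoiding path that the walk avoids with positive probability. This is impossible by Wiener's test \cite{LL}, since by \eqref{pathcap} the $j$th term of the Wiener series is at least $c/j$.
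\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Let $A_r$ be either of the events in Lemma \ref{arms}. It depends only on the arrows in $B_{r+1}$. Let $Z_r$ count the trajectories that hit $B_{r+1}$, arrive in $[0,1]$, and find $A_r$ holding just before they arrive. Then $\E Z_r=\Cp(B_{r+1})\Prob(A_r)\le Cr\Prob(A_r)$. The times in $[0,1]$ at which $A_r$ holds form at most $Z_r$ intervals, plus one more if $A_r$ holds at time $1$. These sets of times decrease with $r$, and their expected length is $\Prob(A_r)\to0$.

For four points, the set of times is empty with probability tending to one. For three points, Fatou's lemma gives $\liminf_r Z_r<\infty$ almost surely, so the intersection over $r$ is finite. Whenever $N(\tau)\ge3$ (respectively $4$), there are three (respectively four) vertices in distinct trees, two of which are adjacent. A countable union over vertices and unit time intervals finishes the proof.
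\end{proof}

\section{Proof of Theorem \ref{merge}}\label{mid}
From now on we work in $\Z^d$. Two trees can be joined by a trajectory that hits a path in each of them. We show that for $d=5,6$ this happens at an infinite rate. Fix $x\ne y$ and let
\[
g_n=\Prob(x\con y\text{ at time }1/n\mid\F_0).
\]

\begin{lem}\label{rate}
If $d=6$, then $ng_n\to\infty$ in probability. If $d=5$, then $n^{1/2+\epsilon}g_n\to\infty$ in probability for every $\epsilon>0$.
\end{lem}

\begin{proof}
If $x\con y$ at time $0$, the connection uses finitely many arrows and $g_n\to1$. So we work on the event that $x\ncon y$ at time $0$. Let $\Gamma=\Gamma^0_x\cup\Gamma^0_y$. Let $K_x^n$ and $K_y^n$ consist of the first $n+1$ vertices of the two paths, and put $K=K_x^n\cup K_y^n$. Index a trajectory $w$ hitting $K$ so that its first visit is at time $0$. Call it \emph{good} if
\begin{enumerate}[(a)]
\item $w[0,n]$ meets both $K_x^n$ and $K_y^n$, and
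\item $w[2n+1,\infty)$ is disjoint from $K\cup w[0,2n]$.
\end{enumerate}
The trajectories whose first and last visits to $K$ are at $u$ and $v$, and are $l$ steps apart, have mass $e_K(u)p_l(u,v)e_K(v)$. Since $e_K\ge e_\Gamma$ on $K$, the mass of those satisfying (a) is at least
\[
\Sigma_n:=\sum_{u\in K^n_x}\sum_{v\in K^n_y}\sum_{l\le n}e_\Gamma(u)p_l(u,v)e_\Gamma(v).
\]
In $d\ge5$, with positive probability three independent walks from the origin never return to it and never meet one another's paths after time $0$ \cite{L1}. In particular, given $w[0,n]$, the sets $w[n,2n]$ and $w[2n+1,\infty)$ are disjoint with probability at least $c$. By \eqref{last}, the latter set meets $K\cup w[0,n]$ with probability at most $Cn^{2-d/2}$. So $\nu(\text{good})\ge c\Sigma_n$ for large $n$.

Suppose a good trajectory $w$ arrives in $(0,1/n]$, and no other trajectory arriving in this interval hits $K\cup w[0,2n]$. At time $1/n$ the paths from $x$ and $y$ follow their old arrows until they reach $w[0,2n]$. After that they follow the last exits of $w$. By (b), both then stay in $w[0,2n]$ until they reach $w_{2n}$, so $x\con y$. At most one trajectory can play the role of $w$, and $\Cp(K\cup w[0,2n])\le4n+3$. The Mecke formula therefore gives
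\begin{equation}\label{gS}
g_n\ge n^{-1}\nu(\text{good})\exp\big(-(4n+3)/n\big)\ge c\Sigma_n/n.
\end{equation}

It remains to bound $\Sigma_n$ from below. Generate the two paths by Wilson's algorithm from independent walks $X$ and $Y$. On $\{x\ncon y\}$ they are the loop-erasures of these walks. Extend $X$ to a two-sided walk with range $\mathcal R$, and set
\[
\chi_i=e_{\mathcal R}(X_i)\,\mathbf 1\{X(-\infty,i]\cap X[i+1,\infty)=\emptyset\}.
\]
This sequence is stationary and ergodic, and $\E\chi_0>0$ by the fact about three walks quoted above. The vertices $X_i$ with $0\le i\le m$ and $\chi_i>0$ are distinct and belong to $K_x^m$. Hence
\[
\sum_{u\in K_x^m}e_\Gamma(u)\ge\sum_{i=0}^m\chi_i-\sum_{i=0}^m\sum_{j\ge0}G(X_i,Y_j).
\]
The double sum has mean at most $C\sum_{i\le m}(1+i)^{2-d/2}=o(m)$. By the ergodic theorem, the left side is at least $cm$ outside an event of probability $o(1)$. The same holds for $K_y^m$.

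Given $\delta>0$, choose $M$ such that for large $m$ both $X[0,m]$ and $Y[0,m]$ lie in $B_{M\sqrt m}$ with probability at least $1-\delta$. By the local limit theorem, for all large $m$,
\begin{equation}\label{scale}
\sum_{u\in K^m_x}\sum_{v\in K^m_y}\sum_{m/2<l\le m}e_\Gamma(u)p_l(u,v)e_\Gamma(v)\ge c(\delta)\,m^{3-d/2}
\end{equation}
holds on $\{x\ncon y\}$ outside an event of probability $2\delta$. For $d=5$ take $m=n$. For $d=6$, note that $\Sigma_n$ is at least the sum of the left side of \eqref{scale} over the powers of two $m\in[\sqrt n,n]$. By Markov's inequality, \eqref{scale} holds for at least half of these outside an event of probability $4\delta$, and then $\Sigma_n\ge c'(\delta)\log n$. Since $\delta$ is arbitrary, \eqref{gS} proves the lemma.
\end{proof}

Theorem \ref{merge} is the case $E=\R$ of the next proposition.

\begin{prop}\label{baire}
Let $E\subset\R$ be closed and nonempty. Suppose that $d=6$ and $E=\R$, or that $d=5$ and every nonempty relatively open subset of $E$ has Hausdorff dimension greater than $1/2$. Then almost surely $\{\tau\in E:N(\tau)=1\}$ contains a dense $G_\delta$ subset of $E$.
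\end{prop}

\begin{proof}
Fix $x\ne y$ and a bounded, nonempty, relatively open set $U\subset E$. Let $m_n$ be the largest number of points $\tau_1<\dots<\tau_{m_n}$ in $U$ with gaps at least $1/n$, and fix such points for each $n$. If $d=6$, then $m_n\ge cn$. If $d=5$, then $m_n\ge n^{1/2+\epsilon}$ for some $\epsilon>0$ and infinitely many $n$. By Lemma \ref{rate}, $m_ng_n\to\infty$ in probability along a subsequence.

Let $q_i=\Prob(x\con y\text{ at time }\tau_i\mid\F_{\tau_i-1/n})$, which has the law of $g_n$. If $\sum_iq_i<L$, then more than half of the $q_i$ are below $2L/m_n$. By Markov's inequality this has probability at most $2\Prob(m_ng_n<2L)$. On the other hand, successive conditioning and the inequality $(1-q)\exp(q)\le1$ give
\[
\E\Big[\exp\Big(\sum_iq_i\Big);\ x\ncon y\text{ at every }\tau_i\Big]\le1.
\]
So the probability that $x\ncon y$ at every $\tau_i$ is at most $\exp(-L)+2\Prob(m_ng_n<2L)$. This can be made arbitrarily small.

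Thus almost surely $x\con y$ at one of countably many deterministic times in $U$. None of these is an arrival time, so the connection persists on a neighborhood of that time. Let $U$ run through a countable base. We find that the interior of $\{\tau:x\con y\}$ almost surely meets $E$ in a dense, relatively open set. Intersect over all pairs $x,y$ and apply Baire's theorem.
\end{proof}

\section{Proof of Theorem \ref{stable}}\label{high}
Let $\mathcal H^s$ denote $s$-dimensional Hausdorff measure. Since $\mathcal H^0$ is counting measure, Theorem \ref{stable} is the case $s=0$ of the following.

\begin{prop}\label{cover}
Let $d\ge5$ and $s\in[0,1]$, with $s>3-d/2$. Then $\mathcal H^s\{\tau:N(\tau)<\infty\}=0$ almost surely.
\end{prop}

\begin{proof}
When $x\con y$ and $x\neq y$, define the \emph{link} between them to be the set of arrows used by $\Gamma_x$ and $\Gamma_y$ before they meet. For each possible link $\eta$, with $|\eta|$ arrows, divide $[0,1]$ into $|\eta|$ equal closed intervals. Keep those that contain a time at which all the arrows of $\eta$ are present. The family $\mathcal C_{xy}$ of all kept intervals covers $\{\tau\in[0,1]:x\con y\}$.

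The vertices carrying the arrows of $\eta$ are hit at rate at most $|\eta|$. So from the first time that $\eta$ is present in one of its intervals, it survives to the right endpoint with conditional probability at least $\exp(-1)$. Each interval is therefore kept with probability at most $3\Prob(\eta\text{ is present at time }0)$. Writing $\ell$ for the size of the link at time $0$, we get
\[
\E\sum_{I\in\mathcal C_{xy}}|I|^s\le3\,\E[\ell^{1-s};\,x\con y].
\]
If $x\con y$, the two walks in Wilson's algorithm satisfy $X_i=Y_j$ for some $i,j$ with $i+j\ge\ell\ge|x-y|$. Therefore
\[
\E\sum_{I\in\mathcal C_{xy}}|I|^s\le3\sum_{n\ge|x-y|}(n+1)\,n^{1-s}p_n(x,y)\le C|x-y|^{3-d/2-s}.
\]
Take $y_j=2^j\mathbf e$. The last bound is summable over all pairs $(y_i,y_j)$ with $i<j$. If $\tau\in[0,1]$ and $N(\tau)<\infty$, then for every $J$ there are $j>i\ge J$ with $y_i\con y_j$ at time $\tau$. So these times are covered by $\bigcup_{j>i\ge J}\mathcal C_{y_iy_j}$. The expected sum of $|I|^s$ over this cover tends to zero as $J\to\infty$, and stationarity completes the proof.
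\end{proof}

\section{Hausdorff Dimensions of the Exceptional Sets}\label{HD}
We now prove Theorem \ref{dim}.

\subsection{Lower Bounds}
For $\gamma\in(0,1)$ let $E_\gamma\subset[0,1]$ be the symmetric self-similar Cantor set of dimension $\gamma$. Its $\delta$-neighborhood has Lebesgue measure at most $C\delta^{1-\gamma}$ for $\delta\le 1$, and each of its nonempty relatively open subsets has dimension $\gamma$.

Let $T$ be one of the random sets in Theorem \ref{dim}, and suppose that for each fixed $u$ it almost surely meets $E_\gamma+u$. By Fubini's theorem, $T-E_\gamma$ almost surely has full Lebesgue measure. (The relevant set of pairs, a configuration and a shift $u$, is analytic and hence measurable.) If $T$ is covered by intervals $I_j$ of length at most one, then $T-E_\gamma$ has measure at most $C\sum_j|I_j|^{1-\gamma}$. Hence $\dim_HT\ge1-\gamma$ almost surely.

By Proposition \ref{hit}, this applies to $T=\{N\ge2\}$ for all $\gamma>2-\beta$ when $d=3$, and to $T=\{N\ge k\}$ for all $\gamma>0$ when $d=4$. By Proposition \ref{baire}, it applies to $T=\{N=1\}$ for all $\gamma>1/2$ when $d=5$. We obtain the lower bounds $\beta-1$, $1$ and $1/2$. For $d=6$ the set $\{N=1\}$ is nonempty by Theorem \ref{merge}.

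\subsection{Upper Bounds}
There is nothing to prove for $d=4$, and Proposition \ref{cover} covers $d=5,6$. Let $d=3$ and $\alpha=2-\beta\in(0,1)$. By \eqref{Es} and \eqref{dom}, the event $A_r=A_r(0,\mathbf e)$ has probability at most $Cr^{-\alpha}$. If $A_r$ fails at time $0$, then $0$ and $\mathbf e$ remain connected until a trajectory hits $B_{r+1}$. Splitting according to the first power of two $r$ for which $A_r$ fails, we get
\[
\Prob\big(0\ncon\mathbf e\text{ at some time in }[0,1/n]\big)\le C\sum_{j\ge0}2^{-j\alpha}\min(1,2^j/n)\le Cn^{-\alpha}.
\]
The expected number of intervals $[i/n,(i+1)/n]\subset[0,1]$ containing such a time is thus at most $Cn^{1-\alpha}$. So these times almost surely have Hausdorff dimension at most $1-\alpha=\beta-1$. If $N(\tau)\ge2$, then some pair of adjacent vertices is disconnected at time $\tau$, and hence $\dim_H\{N\ge2\}\le\beta-1$. Finally, by Theorem \ref{three} the sets $\{N\ge2\}$ and $\{N=2\}$ differ by a countable set. This completes the proof of Theorem \ref{dim}.\qed

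\end{document}
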